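\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\wt}{\widetilde}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\title{Counting ordinary eigenforms via determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, for every large prime $p$, at least $p^{8/7-\varepsilon}$ cuspidal eigenforms of level one and weight at most $p+1$ are ordinary at $p$. Consequently, the level one eigenforms of weight at most $K$ have, on average, at least $K^{1/7-\varepsilon}$ ordinary primes. In any fixed even weight $k\geq 4$ and large prime level $N$, we find a prime $p=N^{o(1)}$ at which $N^{1-o(1)}$ newforms are ordinary.
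\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $f$ be a normalized cuspidal eigenform of weight $k$ and level prime to $p$. The Galois representation of $f$ is crystalline at $p$, and much is now known about how its reduction $\rhobar_f|_{G_{\Q_p}}$ constrains the slope $v_p(a_p(f))$. For instance, suppose that $p$ is odd, $k$ is even and the reduction is reducible. Bergdall and Levin showed that the slope is then at most $\lfloor \frac{k-1}{p}\rfloor$ (\cite{BL}). Under genericity hypotheses, Liu, Truong, Xiao and Zhao reached the bound $\lfloor\frac{k-1}{p+1}\rfloor$ suggested by Gouv\^ea's computations, and they determined the slopes exactly (\cite{LTXZ}; see also \cite{Gouvea-slopes,BG,Wang}).

These theorems account for the data only because actual eigenforms seem nearly always to have reducible reduction. That is a global phenomenon, and it is the subject of this paper.

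\subsection{Main results}

Fix an embedding $\overline{\Q}\hookrightarrow\overline{\Q}_p$ for each $p$, and call $f$ \emph{ordinary at $p$} if $v_p(a_p(f))=0$. Every $\rhobar_f$ is a twist of a representation occurring in weight at most $p+1$. In those weights, theorems of Deligne and Fontaine say that $\rhobar_f|_{G_{\Q_p}}$ is reducible exactly when $f$ is ordinary (\cite[Theorems 2.5, 2.6 and 3.4]{Edixhoven}). So the problem is to count ordinary forms of weight at most $p+1$.

In level one there are about $p^2/48$ eigenforms in this range, and almost all are expected to be ordinary. (The count of their reductions is studied in \cite{Khare,CG}.) The constructions that we know of give far fewer. Weight two forms of level $p$ produce about $p/12$ ordinary forms in weight $p+1$ (\cite{Serre}), dihedral representations produce $O(p^{1/2}\log p)$ in weight $(p+1)/2$, and Eisenstein congruences give at most one residual representation in each weight. Our first theorem gains a power of $p$ over all of these.

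Write $o_p(k)$ for the number of isomorphism classes among the $\rhobar_f$, as $f$ runs over the eigenforms in $S_k(\mathrm{SL}_2(\Z))$ that are ordinary at $p$.

\begin{thm}\label{thm:weight}
Let $\varepsilon>0$ and let $p$ be a sufficiently large prime. Then $o_p(k)\geq p^{1/7-\varepsilon}$ for at least $p^{1-\varepsilon}$ even weights $4\leq k\leq p+1$.
\end{thm}

One can also fix $f$ and vary $p$. Ordinary primes are plentiful in weights two and three, by an argument of Serre and Ogus (\cite{Ogus}). In weight at least four, no form without complex multiplication is known to have infinitely many (cf.\ \cite{Gouvea-story}). Theorem \ref{thm:weight} gives a polynomial lower bound on average.

\begin{cor}\label{cor:primes}
Let $\varepsilon>0$. For large $K$, the level one cuspidal eigenforms of weight at most $K$ have, on average, at least $K^{1/7-\varepsilon}$ ordinary primes $p<K$.
\end{cor}

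Our second theorem treats a fixed weight and a growing level. Here the lower bound matches the dimension, which is about $(k-1)N/12$, up to a factor $N^{o(1)}$.

\begin{thm}\label{thm:level}
Let $k\geq4$ be even. There are constants $A,c>0$, depending on $k$, such that the following hold for all large primes $N$.
\begin{enumerate}[label=(\alph*)]
\item There is a prime $p\leq \exp(A\sqrt{\log N})$ at which at least $N\exp(-A\sqrt{\log N})$ newforms in $S_k(\Gamma_0(N))$ are ordinary.
\item The newforms in $S_k(\Gamma_0(N))$ have, on average, at least $c\log N$ ordinary primes $p\leq N^{1/4}$.
\end{enumerate}
\end{thm}

Both theorems are unconditional, and both fall well short of what should be true. We do not obtain a positive proportion of ordinary forms in either setting, and we prove nothing about an individual form.

\subsection{Method}

Both proofs compare the size of a non-zero integral determinant with the power of $p$ dividing it. This is an old device. It underlies the bound for the index of irregularity coming from Maillet's determinant (\cite{Carlitz}), and the archimedean bounds for congruences between newforms in \cite{MP}. The obstacle in our problem is that $T_p$ might be non-zero but nilpotent modulo $p$, so a lower bound for its rank does not produce ordinary forms.

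For Theorem \ref{thm:weight}, we remove the nilpotent part by taking traces. Let $\ell$ and $\ell'$ run over primes of size $M$. Modulo $p$, the matrix of traces of $T_pT_\ell T_{\ell'}$ on modular forms of weight $k$ has rank at most $o_p(k)+1$. Up to sign, its entries are
\[
\sum_{t>0}t^{k-2}H(4p\ell\ell'-t^2),
\]
where $H$ is the Hurwitz class number. As $k$ varies, these matrices are the components of the reduction of a single rational matrix $\wt\Theta$, with roughly $pM$ rows. We show that almost all of the non-zero singular values of $\wt\Theta$ are at most about $p^{3/4}M^{7/4}$. If $M$ is a little less than $p^{1/7}$, this is less than $p$, and so a positive proportion of the rank survives modulo $p$.

Most of the work lies in showing that $\wt\Theta$ has large rank in characteristic zero. A direct moment argument fails, because $\wt\Theta$ is close to a matrix of small rank. We expand the class numbers in Zagier's Dirichlet series, much as in \cite{SY}. We then project away the terms of small modulus and detect those of modulus near $M^{1/2}$ with a test matrix built from Jacobi sums.

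For Theorem \ref{thm:level}, we bound the nilpotent part instead. It comes from congruences, so it is controlled for all $p$ at once by a discriminant of size $\exp(O(N\log N))$. The easy lower bound for the rank of $T_p$ modulo $p$ has order $N/p$, which just fails to beat this after summing over $p$. Expansion in the supersingular isogeny graph gains a factor $\log p$, and that is enough. Triangular systems are used in a similar way in \cite{Merel} to prove linear independence modulo a prime.

\section{Ordinary forms and a matrix of class numbers}\label{sec:matrix}

In this section we reduce Theorem \ref{thm:weight} to a question about the singular values of an explicit matrix.

\subsection{Background}

For a complex matrix $A$, write $\sigma_1\geq\sigma_2\geq\cdots$ for its singular values. Put $\|A\|=\sigma_1$, $\|A\|_j=(\sum_i\sigma_i^j)^{1/j}$ and $\langle A,B\rangle=\tr(AB^*)$.

\begin{lemma}\label{lem:linalg}
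Let $A$ and $B$ be complex matrices of the same size, and let $r=\rank A$.
\begin{enumerate}[label=(\alph*)]
\item If $A$ has integer entries and has rank $r'$ modulo $p$, then $p^{r-r'}\leq\sigma_1(A)\cdots\sigma_r(A)$.
\item $|\langle A,B\rangle|\leq r^{1/4}\|A\|_2\|B\|_4$.
\item If $\rank B\leq r_0$, then $\sum_{i>r_0}\sigma_i(A)^2\leq\|A-B\|_2^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), every $r\times r$ minor of $A$ is divisible by $p^{r-r'}$. By the Cauchy--Binet formula, the squares of these minors sum to $(\sigma_1\cdots\sigma_r)^2\neq0$. For (b), apply H\"older's inequality to von Neumann's bound $|\langle A,B\rangle|\leq\sum_{i\leq r}\sigma_i(A)\sigma_i(B)$. Part (c) is the Eckart--Young theorem.
\end{proof}

Through the end of Section \ref{sec:singular}, we fix $0<\delta<1/100$, assume that $p$ is large, and set
\begin{equation}\label{eqn:params}
Q=p^{1/14-\delta},\quad M=Q^2,\quad X=p^{1/2}M,\quad Y=p^{1/4},\quad Z=p^{1/13}.
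\end{equation}
We write $x\lessapprox y$ if $|x|\ll_{\varepsilon}p^\varepsilon y$ for every $\varepsilon>0$. Implied constants may depend on $\delta$.

Let $L$ and $L'$ be the sets of primes in $(M,2M]$ and $(2M,4M]$. Both have $\asymp M/\log M$ elements. The letter $m$ always denotes a product $p\ell\ell'$ with $\ell\in L$ and $\ell'\in L'$. Thus $m$ is a product of three distinct primes, and $2X^2<m\leq 8X^2$. If $t^2<4m$, then $|t|<6X<p/2$.

Let $\Gamma=\F_p^\times/\{\pm1\}$ and $g=|\Gamma|=(p-1)/2$. The integers $0<t<p/2$ represent the elements of $\Gamma$. Given a family $A=(A_t)_{0<t<p/2}$ of $L\times L'$ matrices, define
\[
\wt A=\sum_tA_t\otimes[t],\qquad A(\chi)=\sum_t\chi(t)A_t.
\]
Here $[t]$ is the permutation matrix of $t$ acting on $\Gamma$, and $\chi$ is a complex character of $\Gamma$. The matrix $\wt A$ is unitarily equivalent to $\bigoplus_\chi A(\chi)$, and
\begin{equation}\label{eqn:parseval}
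\langle\wt A,\wt B\rangle=g\sum_t\langle A_t,B_t\rangle.
\end{equation}

\subsection{The trace formula modulo $p$}

Let $H(n)\in\frac16\Z$ be the Hurwitz class number for $n>0$, and set $H(n)=0$ for $n<0$. Define a family $\Theta$ by
\[
\Theta_t(\ell,\ell')=H(4p\ell\ell'-t^2).
\]
For even $4\leq k\leq p+1$, let $r_k$ be the rank modulo $p$ of $\sum_tt^{k-2}\Theta_t$.

\begin{prop}\label{prop:trace}
We have $r_k\leq o_p(k)+1$. The integer matrix $6\wt\Theta$ has rank $\sum_kr_k$ modulo $p$.
\end{prop}
\begin{proof}
Since $m$ is not a square, the Eichler--Selberg trace formula (\cite{Zagier-trace}) reads
\[
\tr(T_m\mid S_k)=-\frac12\sum_{t^2<4m}P_k(t,m)H(4m-t^2)-\frac12\sum_{dd'=m}\min(d,d')^{k-1},
\]
where $P_k(t,m)$ is the coefficient of $x^{k-2}$ in $(1-tx+mx^2)^{-1}$. We have $P_k(t,m)\equiv t^{k-2}\bmod p$. Since $\ell\ell'<p$, the last term is $-(1+\ell^{k-1})(1+\ell'^{k-1})$. Hence, in $\overline{\F}_p$,
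\[
-\sum_{t>0}t^{k-2}\Theta_t(\ell,\ell')=(1+\ell^{k-1})(1+\ell'^{k-1})+\sum_fa_p(f)a_\ell(f)a_{\ell'}(f),
\]
where $f$ runs over the eigenforms in $S_k$. Only ordinary $f$ contribute, and the reduction of the vector $(a_\ell(f))_{\ell\in L}$ depends only on $\rhobar_f$. So the columns lie in a space of dimension at most $o_p(k)+1$.

For the second claim, note that $\F_p[\Gamma]$ is a product of $g$ copies of $\F_p$. The corresponding characters are $t\mapsto t^{k-2}$ for $k=4,6,\dotsc,p+1$.
\end{proof}

\section{Averages of class numbers}\label{sec:averages}

Here we write $H(4m-t^2)$ as a series of periodic functions of $t$, and we bound the segments of that series in mean square. All estimates are uniform in $m$.

\subsection{Notations}

If $\phi$ is a periodic function of $t\in\Z$, write $\E(\phi)$ for its mean. Suppose that $\phi$ has period $n$, and that $w$ is a finitely supported function on $\Z$ of total variation at most $V$. Partial summation gives
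\begin{equation}\label{eqn:periodic}
\sum_tw(t)\phi(t)=\E(\phi)\sum_tw(t)+O\bigl(Vn\,\E|\phi|\bigr).
\end{equation}

For $b\geq1$, let $\varrho_b=\varrho_b(t,m)$ be the number of roots of $y^2-ty+m$ in $\Z/b\Z$. Define $\lambda_b=\lambda_b(t,m)$ by
\[
\sum_b\lambda_bb^{-s}=\frac{\zeta(2s)}{\zeta(s)}\sum_b\varrho_bb^{-s}.
\]
Then $\lambda_b$ is multiplicative in $b$, and it depends only on $t$ and $m$ modulo $b$. For a prime $q$ and $j\geq1$, we have $\lambda_{q^j}=\varrho_{q^j}-\lambda_{q^{j-1}}$. In particular, $\lambda_q=\leg{t^2-4m}{q}$ if $q$ is odd. For an interval $I$, we put
\[
\Lambda_I=\Lambda_I(t,m)=\sum_{b\in I}\frac{\lambda_b}{b}.
\]

We use the following facts from \cite[Proposition 3]{Zagier-zeta} and the class number formula. Suppose that $t^2-4m=dF^2<0$, where $d$ is a fundamental discriminant with character $\chi_d$. Then
\begin{equation}\label{eqn:zagier}
\sum_b\lambda_bb^{-s}=L(s,\chi_d)\sum_{u\mid F}\mu(u)\chi_d(u)u^{-s}\sum_{v\mid F/u}v^{1-2s},
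\end{equation}
and
\begin{equation}\label{eqn:classnumber}
H(4m-t^2)=\alpha(m,t)\Lambda_{[1,\infty)},\qquad\text{where}\quad \alpha(x,t)=\frac1\pi\sqrt{\max(4x-t^2,0)}.
\end{equation}

\subsection{Small moduli}

Let $s(b)$ be the product of the primes that divide $b$ exactly once, and put $\gamma(b)=\gcd(s(b),m)/s(b)$. The integer $b/s(b)$ is powerful, and the reciprocals of the powerful numbers $\geq x$ sum to $O(x^{-1/2})$. Since $m$ has only three prime factors, it follows that
\begin{equation}\label{eqn:gamma}
\sum_{b\geq x}\frac{\gamma(b)}{b}\ll x^{-1/2}\sum_s\frac{\gcd(s,m)}{s^{3/2}}\ll x^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:means}
With means taken over $t$, we have
\begin{enumerate}[label=(\alph*)]
\item $\E(\lambda_b^2)\ll_\varepsilon b^\varepsilon$;
\item $|\E(\lambda_b)|\leq\gamma(b)$;
\item $\sum_{j\geq0}\E(\lambda_{q^j})q^{-j}$ equals $1$ for a prime $q\nmid m$, and $1+1/q$ for a prime $q\mid m$.
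\end{enumerate}
\end{lemma}
\begin{proof}
By the Chinese remainder theorem, the means of $\varrho_b$, $\varrho_b^2$ and $\lambda_b$ are multiplicative in $b$. Let $q$ be prime and $j\geq1$.

Suppose that $q\nmid m$. Each unit $y$ modulo $q^j$ is a root for exactly one $t$, and a non-unit is never a root. So $\E(\varrho_{q^j})=1-1/q$. Thus $\E(\lambda_{q^j})$ is $-1/q$ for odd $j$ and $1$ for even $j$.

Still assuming $q\nmid m$, the integer $q^j\E(\varrho_{q^j}^2)$ counts pairs of units with $(y-y')(yy'-m)\equiv0\bmod q^j$. For such a pair there is $0\leq i\leq j$ with $q^i\mid y-y'$ and $q^{j-i}\mid yy'-m$. Put $n=\min(i,j-i)$. Then $y^2\equiv m\bmod q^n$, which leaves at most $4q^{j-n}$ choices for $y$. Given $y$, there are at most $q^n$ choices for $y'$. Hence $\E(\varrho_{q^j}^2)\leq4(j+1)$.

Now suppose that $q\mid m$. If $q\nmid t$, there are two roots modulo $q^j$. If $q\mid t$, there is one root when $j=1$ and none when $j\geq2$. So $\varrho_{q^j}\leq2$, and $\E(\lambda_{q^j})=1-1/q$ for all $j\geq1$.

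These calculations prove (b) and (c), and they show that $\E(\varrho_b^2)\ll_\varepsilon b^\varepsilon$. Since $|\lambda_b|\leq\sum_{b'\mid b}\varrho_{b'}$, part (a) follows.
\end{proof}

\begin{lemma}\label{lem:middle}
If $1\leq B\leq Q$ and $I\subseteq[B,Y]$ is an interval, then $\sum_{0<t<6X}\Lambda_I^2\lessapprox X/B$.
\end{lemma}
\begin{proof}
The mean $\E(\lambda_b\lambda_{b'})$ is a product of local factors. A prime $q$ dividing $bb'$ exactly once contributes $\E(\lambda_q)$. By Lemma \ref{lem:means}(a) and Cauchy--Schwarz, the other primes together contribute $\lessapprox1$. So $\E(\lambda_b\lambda_{b'})\lessapprox\gamma(bb')$.

Expand the square and apply \eqref{eqn:periodic} with $n=bb'$. By \eqref{eqn:gamma} and the divisor bound, the sum is
\[
\lessapprox X\sum_{b,b'\in I}\frac{\gamma(bb')}{bb'}+Y^2\lessapprox\frac XB+Y^2.
\]
Finally, $Y^2\leq X/Q$ by \eqref{eqn:params}.
\end{proof}

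\subsection{Large moduli}

We will use Heath-Brown's quadratic large sieve (\cite[Corollary 3]{HB}). It says that if $\chi$ runs over the real primitive characters of conductor at most $D$, then
\begin{equation}\label{eqn:HB}
\sum_\chi\Bigl|\sum_{n\leq n_0}x_n\chi(n)\Bigr|^2\ll_\varepsilon(Dn_0)^\varepsilon\, n_0(D+n_0)\max_n|x_n|^2.
\end{equation}

\begin{lemma}\label{lem:tail}
We have $\sum_{t^2<4m}\Lambda_{(Y,\infty)}^2\lessapprox X/Z$.
\end{lemma}
\begin{proof}
Let $D=32X^2$, and let $d$ run over the fundamental discriminants in $[-D,0)$. Put $\tau_d(y)=\sum_{b>y}\chi_d(b)/b$, so that $\tau_d(y)\ll\log p$ for all $y>0$. We claim that
\begin{equation}\label{eqn:twelfth}
\sum_d|\tau_d(y)|^{12}\lessapprox1+Dy^{-6}\qquad(1\leq y\leq Y).
\end{equation}
The terms $b>D^2$ contribute $O(1/D)$ to $\tau_d(y)$, which is negligible. Divide the other terms among $O(\log p)$ intervals, each contained in some $(B,2B]$ with $B\geq y$. The sixth power of the sum over such an interval is a character sum of length $O(B^6)$ with coefficients $\lessapprox B^{-6}$. So \eqref{eqn:twelfth} follows from \eqref{eqn:HB}.

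Call $d$ \emph{exceptional} if $|\tau_d(Y/e)|>(e/Z)^{1/2}$ for some integer $1\leq e\leq Z$. By \eqref{eqn:twelfth}, the number of exceptional $d$ is
\[
\lessapprox\sum_{e\leq Z}(Z/e)^6(1+De^6Y^{-6})\ll Z^6+DZ^7Y^{-6}\ll Z^6.
\]
The last step holds because $D\ll p^{9/7}$ and $\frac97+\frac1{13}<\frac32$. For a given $d$, the equation $t^2-4m=dF^2$ has $O(1)$ solutions, since each gives an algebraic integer of norm $m$ in $\Q(\sqrt d)$.

By \eqref{eqn:zagier}, the sequence $\lambda_b$ is the Dirichlet convolution of $\chi_d$ with a function $\kappa$ that is supported on the divisors of $F^2$ and satisfies $|\kappa(e)|\leq e^{1/2}$. Hence
\[
|\Lambda_{(Y,\infty)}|\leq\sum_{e\mid F^2}e^{-1/2}|\tau_d(Y/e)|.
\]
This is always $\lessapprox1$, and it is $\lessapprox Z^{-1/2}$ when $d$ is not exceptional. So the sum in the lemma is $\lessapprox Z^6+X/Z$. Since $X\geq Z^7$, we are done.
\end{proof}

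\section{Singular values}\label{sec:singular}

We now show that $\wt\Theta$ is close to a matrix of small rank, and that its own rank is nevertheless almost maximal. Both facts are needed to pass to characteristic $p$.

\subsection{An approximation of small rank}

Let $1\leq C\leq Q$. Let $B$ run over the powers of $2$ in $[1,C]$, and put $I_B=[B,2B)\cap[1,C]$. For $\ell\in L$, let $\ell_B$ be the largest integer multiple of $MB/C$ that is at most $\ell$. Define families $\Theta^C$ and $R^C$ by
\[
\Theta^C_t(\ell,\ell')=\sum_B\alpha(p\ell_B\ell',t)\,\Lambda_{I_B}(t,p\ell\ell'),\qquad R^C=\Theta-\Theta^C.
\]
The $(\ell,\ell')$ entries of both vanish unless $t^2<4m$.

\begin{prop}\label{prop:approx}
There is a subspace $P_C\subseteq\C^L$ of dimension at most $4C^2$ that contains every column of every $\Theta_t^C$. Moreover,
\[
\|\wt R^C\|_2^2\lessapprox pM^2X^3/C.
\]
\end{prop}
\begin{proof}
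For $b\in I_B$, the function $\ell\mapsto \alpha(p\ell_B\ell',t)\lambda_b(t,p\ell\ell')$ depends only on $\ell_B$ and on $\ell\bmod b$. The functions of $\ell$ with this property form a space of dimension at most $b(C/B+2)\leq4C$. Let $P_C$ be the sum of these spaces over $b\leq C$.

By \eqref{eqn:classnumber}, for $t^2<4m$ we have
\[
R^C_t(\ell,\ell')=\sum_B\bigl(\alpha(m,t)-\alpha(p\ell_B\ell',t)\bigr)\Lambda_{I_B}+\alpha(m,t)\bigl(\Lambda_{(C,Y]}+\Lambda_{(Y,\infty)}\bigr).
\]
Here $\alpha(m,t)\ll X$, and $\alpha(m,t)-\alpha(p\ell_B\ell',t)\ll X(B/C)^{1/2}$. Lemmas \ref{lem:middle} and \ref{lem:tail} give
\[
\sum_tR^C_t(\ell,\ell')^2\lessapprox X^2\Bigl(\sum_B\frac BC\cdot\frac XB+\frac XC+\frac XZ\Bigr)\lessapprox\frac{X^3}C.
\]
Now sum over $\ell$ and $\ell'$, and use \eqref{eqn:parseval}.
\end{proof}

\subsection{A test matrix}

In this subsection and the next, $q$ runs over the primes in $(Q,2Q]$. None of them divides $m$. The letter $\psi$ runs over the Dirichlet characters modulo these primes with $\psi^2\neq1$. There are $O(M)$ such characters. Define
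\[
J_\psi=\frac1{q-1}\sum_{u\in\F_q^\times}\leg{1-u}{q}\overline\psi(u),\qquad G_q(t,m)=\sum_{\psi\bmod q}J_\psi\,\psi(4m)\overline\psi(t)^2.
\]
The evaluation of Jacobi sums gives $|J_\psi|=q^{1/2}/(q-1)$. For the two omitted characters, the same expression has absolute value $1/(q-1)$. By Fourier inversion on $\F_q^\times$, we have $G_q=\leg{t^2-4m}{q}+O(1/q)$ when $q\nmid t$. Also $G_q=0$ when $q\mid t$, and $G_q$ is real-valued. Therefore
\begin{equation}\label{eqn:G}
G_q\ll1,\qquad\E(G_q)=0,\qquad\E(G_q\lambda_q)=1+O(1/q).
\end{equation}

Fix a smooth function $W\geq0$, supported in $[1,2]$ and not identically zero. Our test family is
\[
\Psi_t(\ell,\ell')=W(t/X)\sum_qG_q(t,p\ell\ell').
\]

\begin{lemma}\label{lem:correlation}
For $1\leq C\leq Q$, we have $\langle\wt R^C,\wt\Psi\rangle\gg pM^2X^2/(\log p)^3$.
\end{lemma}
\begin{proof}
By \eqref{eqn:parseval}, it suffices to show, for each pair $(\ell,\ell')$, that
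\[
\sum_tR^C_t\Psi_t\gg X^2/\log p.
\]
On the support of $\Psi$ we have $\alpha(m,t)\asymp X$, and
\[
R_t^C=\alpha(m,t)\Lambda_{[1,Y]}-\Theta_t^C+\alpha(m,t)\Lambda_{(Y,\infty)}.
\]

Consider the third term. We have $\E(G_qG_{q'})=0$ for $q\neq q'$, so \eqref{eqn:periodic} gives $\sum_t\Psi_t^2\ll XQ+Q^4\ll XQ$. By Lemma \ref{lem:tail} and Cauchy--Schwarz, this term contributes $\lessapprox X^2(Q/Z)^{1/2}\leq X^2p^{-1/364}$.

For the other two terms, apply \eqref{eqn:periodic} to $\phi=\lambda_bG_q$. The weights are $W(t/X)\alpha(x,t)$ with $x\leq8X^2$, and they have total variation $O(X)$. After dividing by $b$ and summing over $b\leq Y$ and over $q$, the errors total $\lessapprox XYQ^2=X^2p^{-1/4}$.

It remains to find the main terms. Write $b=q^jb'$ with $q\nmid b'$, so that
\[
\E(\lambda_bG_q)=\E(\lambda_{b'})\,\E(\lambda_{q^j}G_q).
\]
This vanishes when $j=0$. In particular $\Theta^C$ has no main term, because $C<q$. By Lemma \ref{lem:means}, \eqref{eqn:gamma} and \eqref{eqn:G},
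\[
\sum_{b\leq Y}\frac{\E(\lambda_bG_q)}b=\frac{1+O(1/q)}q\sum_{\substack{b'\leq Y/q\\ q\nmid b'}}\frac{\E(\lambda_{b'})}{b'}+O(q^{-3/2})=\frac{1+o(1)}q.
\]
So the main term is $(1+o(1))\sum_qq^{-1}\sum_tW(t/X)\alpha(m,t)\gg X^2/\log p$.
\end{proof}

\begin{lemma}\label{lem:test}
The matrix $\wt\Psi$ satisfies the following.
\begin{enumerate}[label=(\alph*)]
\item $\|\wt\Psi\|_4^4\lessapprox pM^4X^2$.
\item If $\Pi$ is the orthogonal projection of $\C^L$ onto a subspace $P$, then
\[
\|(\Pi\otimes1)\wt\Psi\|_2^2\ll pM^2X\dim P/Q.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be the matrix whose columns are the vectors $v_\psi=(\psi(\ell))_{\ell\in L}$. Let $V'$ be the matrix whose rows are the vectors $(\psi(\ell'))_{\ell'\in L'}$. Then $\Psi(\chi)=V\diag(s_\psi(\chi))V'$, where
\[
s_\psi(\chi)=J_\psi\,\psi(4p)S_\psi(\chi),\qquad S_\psi(\chi)=\sum_tW(t/X)\chi(t)\overline\psi(t)^2.
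\]
The $\psi$ are distinct primitive characters of conductor at most $2Q$. So the large sieve (\cite[Theorem 7.13]{IK}) shows that $\|V\|^2$ and $\|V'\|^2$ are $O(M+Q^2)=O(M)$.

We claim that, for each $\psi$,
\begin{equation}\label{eqn:moments}
\sum_\chi|S_\psi(\chi)|^2\ll pX,\qquad\sum_\chi|S_\psi(\chi)|^4\lessapprox pX^2.
\end{equation}
The first bound is orthogonality. For the second, the trivial character contributes $O(q^4)$, by \eqref{eqn:periodic}.

If $\chi\neq1$, then $\chi\overline\psi{}^2$ is primitive modulo $pq$, and Poisson summation gives
\[
|S_\psi(\chi)|=\frac X{\sqrt{pq}}\Bigl|\sum_{h\neq0}\overline\chi(h)\psi(h)^2\,\widehat W\Bigl(\frac{hX}{pq}\Bigr)\Bigr|.
\]
With negligible error, we may restrict to $|h|\leq h_0=p^{1+\varepsilon}q/X$. Since $pq/X\leq2p^{1/2}/Q$, we have $h_0^2<p/2$ when $\varepsilon$ is small. So a congruence $h_1h_2\equiv\pm h_3h_4\bmod p$ among such integers is an equality, and it has $\lessapprox h_0^2$ solutions. By orthogonality, the fourth moment is $\lessapprox X^4(pq)^{-2}\cdot ph_0^2=p^{1+2\varepsilon}X^2$. This proves \eqref{eqn:moments}.

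For (a), we now have
\[
\|\wt\Psi\|_4^4\leq\|V\|^4\|V'\|^4\sum_{\psi,\chi}|s_\psi(\chi)|^4\lessapprox M^4\cdot M\cdot pX^2Q^{-2}=pM^4X^2.
\]
For (b), we have
\[
\sum_\chi\|\Pi\Psi(\chi)\|_2^2\leq\|V'\|^2\sum_\psi\|\Pi v_\psi\|^2\sum_\chi|s_\psi(\chi)|^2\ll M\cdot\|\Pi V\|_2^2\cdot\frac{pX}Q,
\]
and $\|\Pi V\|_2^2\leq\|V\|^2\dim P\ll M\dim P$.
\end{proof}

\subsection{The rank in characteristic zero}

\begin{thm}\label{thm:rank}
The rank of $\wt\Theta$ is $p^{1+o(1)}M$ as $p\to\infty$.
\end{thm}
\begin{proof}
Let $r$ be the rank. Certainly $r\leq g|L|\leq pM$.

Fix a small $\eta>0$ and put $C=Qp^{-\eta}$. Let $\Pi$ be the orthogonal projection onto $P_C$, and set
\[
A=\bigl((1-\Pi)\otimes1\bigr)\wt\Theta=\bigl((1-\Pi)\otimes1\bigr)\wt R^C.
\]
The first expression shows that $\rank A\leq r$. The second shows that $\|A\|_2\leq\|\wt R^C\|_2$, and that
\[
\langle A,\wt\Psi\rangle=\langle\wt R^C,\wt\Psi\rangle-\langle\wt R^C,(\Pi\otimes1)\wt\Psi\rangle.
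\]
By Proposition \ref{prop:approx} and Lemma \ref{lem:test}(b), the last term is
\[
\lessapprox\Bigl(\frac{pM^2X^3}C\cdot\frac{pM^2XC^2}Q\Bigr)^{1/2}=p^{1-\eta/2}M^2X^2.
\]
So Lemma \ref{lem:correlation} gives $pM^2X^2\lessapprox|\langle A,\wt\Psi\rangle|$. Lemmas \ref{lem:linalg}(b) and \ref{lem:test}(a) now yield
\[
(pM^2X^2)^4\lessapprox r\,(pM^2X^3/C)^2\,pM^4X^2.
\]
That is, $p^{1-2\eta}M=pC^2\lessapprox r$. As $\eta$ was arbitrary, the theorem follows.
\end{proof}

\section{Growing level}\label{sec:level}

This section is independent of the previous three. Fix an even $k\geq4$, and let $N$ be a large prime. Let $f_1,\dotsc,f_d$ be the newforms in $S_k(\Gamma_0(N))$, so that $d\asymp_kN$. For a prime $5\leq p\leq N^{1/4}$, let $d_p$ be the number of $f_j$ that are ordinary at $p$. We bound $d_p$ from below in terms of one integer that does not depend on $p$.

\subsection{The discriminant}

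Let $\mathcal S$ be the set of isomorphism classes of supersingular elliptic curves over $\overline{\F}_N$. Write $\mathrm{Ta}_p(E)$ for the Tate module of $E$, and define
\[
\cM=\bigoplus_{E\in\mathcal S}\bigl(\Sym^{k-2}\mathrm{Ta}_p(E)\bigr)_{\Aut(E)}.
\]
This is a free $\Z_p$-module, because $p\geq5$. For every prime $\ell\neq N$, including $\ell=p$, there is an operator
\[
T_\ell(E,v)=\sum_{C}(E/C,\phi_{C*}v).
\]
Here $C$ runs over the subgroups of $E$ of order $\ell$, and $\phi_C\colon E\to E/C$ is the quotient map. By the work of Deuring and Eichler, the module $\cM\otimes\overline{\Q}_p$ with these operators is isomorphic to the span of $f_1,\dotsc,f_d$ (\cite{Eichler,Pizer}).

\begin{lemma}\label{lem:disc}
There is a non-zero integer $\Delta$, independent of $p$, such that $\log|\Delta|\ll_kN\log N$ and
\[
d_p\geq\rank(T_p\mid\cM/p\cM)-v_p(\Delta).
\]
\end{lemma}
\begin{proof}
The forms $\sum_{N\nmid n}a_n(f_j)q^n$ have level $N^2$, and they are linearly independent by multiplicity one. By the valence formula, there are integers $n_1,\dotsc,n_d\leq kN^2$, prime to $N$, with $\det(a_{n_i}(f_j))\neq0$. Put
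\[
\Delta=\det\bigl(a_{n_i}(f_j)\bigr)^2=\det\Bigl(\sum_ja_{n_i}(f_j)a_{n_{i'}}(f_j)\Bigr)_{i,i'}.
\]
The matrix on the right has integer entries. Since $|a_n(f_j)|\leq n^k$, Hadamard's inequality gives $\log|\Delta|\ll_kN\log N$.

Let $u$ be the number of distinct systems among the reductions of $(a_n(f_j))_{N\nmid n}$, and let $u_0$ be the number of these in which $a_p$ reduces to zero. The integer matrix above has rank at most $u$ modulo $p$. So $v_p(\Delta)\geq d-u$.

Each of the $u_0$ non-ordinary systems has an eigenvector in $\cM\otimes\overline{\F}_p$. These vectors are linearly independent and are killed by $T_p$. So the rank of $T_p$ is at most $d-u_0$. Finally, $d_p\geq u-u_0=(d-u_0)-(d-u)$.
\end{proof}

\subsection{The rank of $T_p$}

For $E,E'\in\mathcal S$, let $\beta(E,E')$ be the number of subgroups $C\subset E$ of order $p$ with $E/C\cong E'$. Give $E$ the mass $2/|\Aut(E)|$, which lies in $[1/3,1]$. The total mass is $n=(N-1)/12$. The operator with kernel $\beta$ is self-adjoint for this measure, and it multiplies constants by $p+1$. By the Ramanujan bound in weight two, it has norm at most $2\sqrt p$ on their orthogonal complement (see \cite{Pizer}).

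\begin{prop}\label{prop:graph}
For large $N$ and $5\leq p\leq N^{1/4}$, we have
\[
\rank(T_p\mid\cM/p\cM)\geq\frac{N\log p}{1000\,p}.
\]
\end{prop}
\begin{proof}
Call $E'\in\mathcal S$ \emph{good} if every endomorphism of $E'$ of degree at most $p^2$ lies in $\Z$. By Deuring's lifting theorem, any other curve is the reduction of a curve with complex multiplication by an order of discriminant at most $4p^2$ in absolute value. There are $O(p^3)=O(N^{3/4})$ of these. So at least $n/2$ curves are good.

If $E'$ is good, then $\Aut(E')=\{\pm1\}$. Also $\beta(E,E')\leq1$ for all $E$. Indeed, two $p$-isogenies $\phi_1,\phi_2\colon E\to E'$ satisfy $\phi_2\hat\phi_1=\pm p$, and so $\phi_2=\pm\phi_1$.

Let $U$ be a set of good curves with $|U|\geq n/p$, and put $\nu(E)=\sum_{E'\in U}\beta(E,E')$. Comparing the counting measure with the measure above, we get
\[
\sum_E\nu(E)\geq(p+1)|U|,\qquad\sum_E\nu(E)^2\leq3\Bigl(\frac{(p+1)^2|U|^2}n+4p|U|\Bigr).
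\]
Hence some $E$ satisfies
\begin{equation}\label{eqn:greedy}
1\leq\nu(E)\leq3\Bigl(\frac{(p+1)|U|}n+4\Bigr)\leq\frac{18p|U|}n.
\end{equation}

Start with the set $U_0$ of all good curves. As long as $|U_{i-1}|\geq n/p$, choose $E_i$ satisfying \eqref{eqn:greedy} for $U=U_{i-1}$. Choose $E_i'\in U_{i-1}$ with $\beta(E_i,E_i')=1$, and put
\[
U_i=\{E'\in U_{i-1}:\beta(E_i,E')=0\}.
\]
Then $|U_i|\geq\frac n2(1-18p/n)^i\geq\frac n2e^{-36pi/n}$. So the process runs for at least
\[
\frac{n\log(p/2)}{36p}\geq\frac{N\log p}{1000\,p}
\]
steps.

For each $i$, choose $x_i\in E_i[p]$ outside the kernel of the isogeny $E_i\to E_i'$. Since $k$ is even, the component of $\cM/p\cM$ at $E_i'$ is all of $\Sym^{k-2}E_i'[p]$. The vector $T_p(E_i,x_i^{k-2})$ is non-zero in that component. For $j<i$, the vector $T_p(E_j,x_j^{k-2})$ vanishes there, because $E_i'\in U_j$. So these vectors are linearly independent.
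\end{proof}

\section{Application}\label{sec:application}

We now prove the results of the introduction, and we record a consequence for Galois representations.

\subsection{Level one}

We return to the notation of \eqref{eqn:params}.

\begin{proof}[Proof of Theorem \ref{thm:weight}]
Let $\sigma_1\geq\cdots\geq\sigma_r$ be the non-zero singular values of the integer matrix $6\wt\Theta$. By Theorem \ref{thm:rank}, $r=p^{1+o(1)}M$. The entries of the matrix are $\lessapprox X$, so $\sigma_1\leq p^2$.

Take $C=Qp^{-\delta}$ in Proposition \ref{prop:approx}. The matrix $\wt\Theta^C$ has rank at most
\[
r_0=g\dim P_C\leq2p^{1-2\delta}M=o(r).
\]
By Lemma \ref{lem:linalg}(c),
\[
\frac1{r-r_0}\sum_{i>r_0}\sigma_i^2\lessapprox\frac{pM^2X^3/C}{pM}=p^{3/2+\delta}Q^7=p^{2-6\delta}.
\]
So for large $p$, the geometric mean of $\sigma_{r_0+1},\dotsc,\sigma_r$ is at most $p^{1-2\delta}$. Therefore
\[
\sigma_1\cdots\sigma_r\leq p^{2r_0+(1-2\delta)r}\leq p^{(1-\delta)r}.
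\]
By Lemma \ref{lem:linalg}(a), the rank of $6\wt\Theta$ modulo $p$ is at least $\delta r$. Proposition \ref{prop:trace} then gives $\sum_kr_k\geq p^{1-\delta}M$.

The weights with $r_k\leq p^{-\delta}M$ contribute at most $p^{1-\delta}M/2$ to this sum, and $r_k\leq|L|\leq M$ for every $k$. So at least $p^{1-\delta}/2$ weights satisfy
\[
o_p(k)+1\geq r_k>p^{-\delta}M=p^{1/7-3\delta}.
\]
Taking $\delta<\varepsilon/4$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
Apply Theorem \ref{thm:weight}, with $\varepsilon/3$ in place of $\varepsilon$, to each prime $K/2<p<K$. We obtain at least $K^{15/7-\varepsilon}$ pairs $(f,p)$ in which $f$ has weight at most $K$ and is ordinary at $p$. There are fewer than $K^2$ eigenforms of weight at most $K$.
\end{proof}

\begin{cor}
Let $\varepsilon>0$ and let $p$ be large. There are at least $p^{15/7-\varepsilon}$ isomorphism classes of odd, irreducible representations $\rhobar\colon G_\Q\to\mathrm{GL}_2(\overline{\F}_p)$ that are unramified outside $p$ and reducible on $G_{\Q_p}$. If $\rhobar$ is one of them, then every level one eigenform $f$ of any weight $k$ with $\rhobar_f\cong\rhobar$ satisfies $v_p(a_p(f))\leq\lfloor\frac{k-1}p\rfloor$.
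\end{cor}
\begin{proof}
Let $\omega$ be the mod $p$ cyclotomic character. A representation counted by $o_p(k)$ has determinant $\omega^{k-1}$, so different weights in $[4,p+1]$ give different representations. Its restriction to $G_{\Q_p}$ is reducible, with an unramified constituent. The only globally reducible possibility is $1\oplus\omega^{k-1}$.

An irreducible $\rhobar$ has at least $(p-1)/2$ distinct twists by powers of $\omega$. At most two of these have an unramified constituent at $p$. So the first claim follows from Theorem \ref{thm:weight} by twisting.

For the second claim, suppose that $v_p(a_p(f))>\lfloor\frac{k-1}p\rfloor$. By \cite{BL}, the semisimplification of $\rhobar_f|_{G_{\Q_p}}$ is then induced from an unramified twist of $\omega_2^{k-1}$, where $\omega_2$ is a fundamental character of niveau two. This representation is irreducible, because the even number $p+1$ does not divide the odd number $k-1$. That is a contradiction.
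\end{proof}

\subsection{Prime level}

\begin{proof}[Proof of Theorem \ref{thm:level}]
Call a prime $5\leq p\leq N^{1/4}$ \emph{deficient} if $d_p<\frac{N\log p}{2000\,p}$. By Lemma \ref{lem:disc} and Proposition \ref{prop:graph}, a deficient prime has $v_p(\Delta)\geq\frac{N\log p}{2000\,p}$. Hence there is $A_0=A_0(k)$ with
\begin{equation}\label{eqn:deficient}
\sum_{p\text{ deficient}}\frac{(\log p)^2}p\leq\frac{2000\log|\Delta|}N\leq A_0\log N.
\end{equation}
On the other hand, $\sum_{p\leq x}(\log p)^2/p\sim\frac12(\log x)^2$.

Take $x=\exp(2\sqrt{A_0\log N})$, which is less than $N^{1/4}$ for large $N$. Then some prime $5\leq p\leq x$ is not deficient, and it has $d_p\geq N/(2000x)$. This proves (a).

Now take $x=N^{1/4}$. By \eqref{eqn:deficient}, the primes that are not deficient satisfy $\sum(\log p)^2/p\gg(\log N)^2$. They therefore satisfy $\sum(\log p)/p\gg\log N$. Thus $\sum_pd_p\gg N\log N$, and (b) follows on dividing by $d$.
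\end{proof}

\end{document}
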